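\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\gA}{\mathfrak A}
\newcommand{\gB}{\mathfrak B}
\newcommand{\gF}{\mathfrak F}
\newcommand{\ch}{\mathcal H}
\newcommand{\Ci}{\mathbf C}
\newcommand{\Zi}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Density and mean entropy of invariant pure states\\
for actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the invariant pure states of the shift on $\otimes_GA$, with $G$
infinite and $A\neq\Ci$ unital, are weak$^*$-dense in the invariant states if and
only if $G$ is amenable and $A$ is prime. For spin systems the approximating
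states can be gapped ground states, or can have any non-maximal mean entropy
permitted by semicontinuity. In particular the zero-entropy-density conjecture is
false. We also show that every properly outer action of a countable amenable group
on a separable prime $C^*$-algebra has a faithful covariant irreducible
representation.
\end{abstract}

\section{Introduction}

Let a discrete group $G$ act on a $C^*$-algebra $\gA$. If $G$ is amenable and $\gA$
is unital then invariant states can be obtained by averaging. But averaging usually
destroys purity, and there need not be any state which is both pure and invariant.
One may therefore ask when such states are plentiful, and whether purity restricts
their thermodynamic properties.

Fannes, Nachtergaele and Werner \cite{FNW} proved that each translation invariant
state of the spin chain $\otimes_\Zi M_n$ is a weak$^*$-limit of invariant pure
states, and indeed of unique gapped ground states of finite range interactions.
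Bratteli, Kishimoto and Robinson \cite{BKR} extended the density statement to chains
of prime unital AF-algebras and left open the case of $\otimes_{\Zi^d}M_n$ with
$d>1$. Their main theorem, Theorem~2.1 of \cite{BKR}, provides a substitute. If an
amenable group acts by properly outer automorphisms, and there is a faithful
covariant irreducible representation, then each invariant state is a limit of pure
states which are \emph{almost} invariant in norm. Their examples show that exact
invariance cannot be reached under these hypotheses alone.

A second question concerns entropy. The zero-entropy-density conjecture
\cite{FHM}, \cite{FZ} asserts that invariant pure states of a spin chain have
vanishing mean entropy. Farkas and Zimbor\'as \cite{FZ} showed that the entropy of
an interval can have arbitrarily fast sublinear growth, and further pure states with
unusual entanglement were recently found by Liu and Yi \cite{LY}. Liu and van Luijk
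\cite{LvL} proved that the conjecture is equivalent to another open conjecture, Haag
duality for half-chains. In this paper we settle the density question for shifts
over all infinite groups and we disprove both conjectures.

In Section~2 we treat general actions. We prove that for separable systems the
covariant representation assumed in \cite{BKR} exists as soon as the algebra is
prime. Section~3 contains the main results. For spin systems over any infinite
amenable group we replace almost invariance by exact invariance and obtain the full
analogue of the theorem of \cite{FNW}. We then show, for countable groups and
$0\leq c<\log n$, that a generic invariant state of mean entropy at least $c$ is
pure and has mean entropy exactly $c$. In Section~4 we replace $M_n$ by an arbitrary
prime unital $C^*$-algebra and prove that amenability and primeness are both
necessary.

The proofs in Section~3 combine Baire's theorem with two familiar techniques. One is
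the marker method of symbolic dynamics \cite{Hed}, which we use to store an
approximate tiling of the group, in the spirit of \cite{OW2}, in the spins
themselves. The other is the random coding, or decoupling, argument of quantum
information theory \cite{HHWY}. The entropy theorem has a classical counterpart in
the bilaterally deterministic processes of positive entropy of Ornstein and Weiss
\cite{OW1}.

\section{Covariant irreducible representations and almost invariant pure states for
prime algebras}

Let $\gA_P$ be the set of $y\in\gA$ with $0\leq y\leq1$ and $py=p$ for some non-zero
positive $p\in\gA$. We use proper outerness in the following form (see \cite{Kis},
\cite{OlP} and Section~2 of \cite{BKR}). If $\theta$ is a properly outer
automorphism, $y\in\gA_P$, $a\in\gA$ and $\eps>0$, then there is an $x\in\gA_P$ with
$xy=x$ and $\|xa\theta(x)\|<\eps$. Inner products are linear in the second variable.

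\begin{thm}\label{tcov}
Let $G\neq\{e\}$ be a countable amenable group and $\alpha$ an action of $G$ on a
separable prime $C^*$-algebra $\gA$, with $\alpha_g$ properly outer for $g\neq e$.
Then $\gA$ has a faithful $\alpha$-covariant irreducible representation. Moreover,
given an invariant state $\omega$, finite sets $F\subseteq G$ and
$\gF\subseteq\gA$, and $\eps>0$, there is a pure state $\varphi$ with
\[
\|\varphi\circ\alpha_g-\varphi\|<\eps\quad(g\in F),\qquad
|\varphi(x)-\omega(x)|<\eps\quad(x\in\gF).
\]
\end{thm}

\begin{rem}
An algebra with a faithful irreducible representation is prime. So for separable
systems the representation hypothesis in Theorem~2.1 of \cite{BKR} is equivalent to
primeness. For abelian $G$ this is due to Kishimoto (see Remark~2.2 of \cite{BKR}).
\end{rem}

The proof needs two lemmas. The first is also used in Section~3. For a state $\omega$ on a
unital $C^*$-algebra $\gA$, and $x\in\gA$, set
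\[
d_x(\omega)=\sup\{\,|\psi(x)-\psi(1)\,\omega(x)| : 0\leq\psi\leq\omega\,\}.
\]

\begin{lemma}\label{ld}
The function $d_x$ is weak$^*$ upper semicontinuous. A state $\omega$ is pure if and
only if $d_x(\omega)=0$ for all $x$ in a set with dense linear span.
\end{lemma}

\begin{proof}
The supremum is attained. Hence $\{d_x\geq\eps\}$ is the projection of the compact
set of pairs $(\omega,\psi)$ with $0\leq\psi\leq\omega$ and
$|\psi(x)-\psi(1)\omega(x)|\geq\eps$, and so it is closed. The second statement
holds because $\omega$ is pure exactly when each positive functional it dominates is
proportional to it.
\end{proof}

The second lemma is a standard consequence of proper outerness.

\begin{lemma}\label{lfree}
Under the hypotheses of Theorem~\ref{tcov} there is a faithful irreducible
representation $\pi$ such that the $\pi\circ\alpha_g$, $g\in G$, are mutually
inequivalent. The range of $\pi$ contains no non-zero compact operator.
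\end{lemma}

\begin{proof}
By separability there are non-zero ideals $I_1,I_2,\ldots$ such that every non-zero
ideal contains one of them. Let $(a_k,g_k)$ be a sequence in which each pair
$(a,g)$, with $a$ in a countable dense subset of $\gA$ and $g\neq e$, occurs
infinitely often. Take any $y_0\in\gA_P$. Given $y_{k-1}\in\gA_P$, choose a non-zero
$p\geq0$ with $py_{k-1}=p$. Primeness gives $pI_kp\neq0$, so the closure of $pI_kp$
contains some $y\in\gA_P$. Choose $y_k\in\gA_P$ with $y_ky=y_k$ and
$\|y_ka_k\alpha_{g_k}(y_k)\|<1/k$. Then $y_k\in I_k$ and $y_ky_{k-1}=y_k$.

The states taking the value one at $y_k$ form a decreasing sequence of non-empty
compact faces. Hence some pure state takes the value one at every $y_k$. Let $\pi$
and $\Omega$ be its representation and cyclic vector. Then
$\pi(y_k)\Omega=\Omega$, so $\pi$ vanishes on no $I_k$ and is faithful. Suppose
$\pi\circ\alpha_g=U\pi(\cdot)U^*$ with $U$ unitary and $g\neq e$. Then
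$\pi(\alpha_g(y_k))U\Omega=U\Omega$, and so
$|\langle\Omega,\pi(a_k)U\Omega\rangle|<1/k$ whenever $g_k=g$. Thus $U\Omega$ is
orthogonal to $\pi(\gA)\Omega$, which is impossible. Finally, if $\pi(\gA)$
contained a non-zero compact operator then all faithful irreducible representations
would be equivalent (\cite{Dix}, 4.1.10).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tcov}]
Let $\pi$, acting on $\ch$, be as in Lemma~\ref{lfree}. If $\gA$ has no unit then
the extension of $\pi$ to the unitization has the same properties, and it suffices
to prove the theorem for the unitization. So assume $1\in\gA$. Let
$\gB=\gA\rtimes G$ be the full crossed product, with canonical unitaries $u_g$. Its
state space is compact and metrizable. For $x$ in a countable dense subset of the
unit sphere of $\gA$, $g\in G$ and $k\geq1$, consider the open sets of states of
$\gB$
\begin{align*}
O_1(x,k)&=\{\chi: d_x(\chi|_\gA)<1/k\},\\
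O_2(g,k)&=\{\chi:\chi((u_g-a)^*(u_g-a))<1/k\text{ for some }a\in\gA\},\\
O_3(x)&=\{\chi:\chi(a^*x^*xa)>\chi(a^*a)/4\text{ for some }a\in\gA\}.
\end{align*}
We show that they are dense. Represent $\gB$ on $\ell^2(G,\ch)$ by
\[
(\Pi(a)\zeta)(h)=\pi(\alpha_{h^{-1}}(a))\zeta(h),\qquad
(\Pi(u_g)\zeta)(h)=\zeta(g^{-1}h).
\]
By the choice of $\pi$ the commutant of $\Pi(\gA)$ is $\ell^\infty(G)$. Write
$\chi_\zeta$ for the vector state of a unit vector $\zeta$.

Fix a state $\chi$ of $\gB$ and a finite set $\Lambda\subseteq G$. The formula
$[a_{hl}]\mapsto|\Lambda|^{-1}\sum_{h,l}\chi(u_ha_{hl}u_l^*)$ defines a state on the
algebra of $\Lambda\times\Lambda$ matrices over $\gA$. This algebra acts faithfully
and irreducibly on $\ell^2(\Lambda,\ch)$, without non-zero compact operators. By
Glimm's lemma (\cite{Dix}, 11.2.1) each of its states is a limit of vector states.
So there are unit vectors $\zeta_i$, supported in $\Lambda$, with
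\begin{equation}\label{eglimm}
\langle\zeta_i(h),\pi(a)\zeta_i(l)\rangle\to|\Lambda|^{-1}\chi(u_hau_l^*)
\qquad(h,l\in\Lambda,\ a\in\gA).
\end{equation}
It follows that
\[
\chi_{\zeta_i}(au_g)\to|\Lambda\cap g\Lambda|\,|\Lambda|^{-1}\chi(au_g).
\]
As in \cite{BKR} we take $\Lambda$ to be a F\o lner set. Then $\chi_{\zeta_i}$
eventually lies in a prescribed neighbourhood of $\chi$. Each positive functional
dominated by $\chi_{\zeta_i}|_\gA$ has the form
\[
a\mapsto\sum_{h\in\Lambda}f(h)\,
\langle\zeta_i(h),\pi(\alpha_{h^{-1}}(a))\zeta_i(h)\rangle,\qquad0\leq f\leq1,
\]
and by (\ref{eglimm}) all these inner products converge to the same limit
$|\Lambda|^{-1}\chi(a)$. Hence $d_x(\chi_{\zeta_i}|_\gA)\to0$, and $O_1(x,k)$ is
dense.

We have also shown that the vector states of $\Pi$ are dense. A small perturbation
makes all components $\zeta(h)$ non-zero. Then $\zeta$ is separating for
$\ell^\infty(G)$ and so cyclic for $\Pi(\gA)$. Therefore $\chi_\zeta$ belongs to all
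the sets $O_2(g,k)$ and $O_3(x)$, and these are dense too.

By Baire's theorem the intersection of all the sets is dense. Let $\chi$ belong to
it, with representation $\pi_\chi$ and cyclic vector $\Omega$, and put
$\varphi=\chi|_\gA$. The conditions $O_2$ imply that $\Omega$ is cyclic for
$\pi_\chi(\gA)$. The conditions $O_1$ imply that $\varphi$ is pure, and the
conditions $O_3$ that $\pi_\chi|_\gA$ is faithful. So $\pi_\chi|_\gA$ is faithful,
irreducible and covariant. Finally
\[
\|\varphi\circ\alpha_g-\varphi\|\leq2\|\pi_\chi(u_g)\Omega-\Omega\|
=2\,(2-2\operatorname{Re}\chi(u_g))^{1/2},
\]
and the last statement follows on choosing $\chi$ near the state
$au_g\mapsto\omega(a)$.
\end{proof}

\section{Density of invariant pure states for spin systems over amenable groups}

In this section $G$ is an infinite amenable discrete group, $n\geq2$ and
$\gA=\otimes_GM_n$. We write $\gA_\Lambda$ for the algebra of a set
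$\Lambda\subseteq G$ and $\alpha$ for the shift, so that
$\alpha_g(\gA_\Lambda)=\gA_{g\Lambda}$. For finite $\Lambda$ and $K$ put
\[
\Lambda^K=\{t\in G:tK\subseteq\Lambda\}.
\]
A F\o lner net now means a net of finite sets with
$|\Lambda\triangle\Lambda g|/|\Lambda|\to0$ for all $g$. Along such a net
$|\Lambda|\to\infty$ and $|\Lambda^K|/|\Lambda|\to1$.

Let $S_\Lambda(\omega)$ be the von Neumann entropy of $\omega|_{\gA_\Lambda}$. The
mean entropy of an invariant state is
\begin{equation}\label{emean}
s(\omega)=\lim_\Lambda S_\Lambda(\omega)/|\Lambda|=\inf_BS_B(\omega)/|B|,
\end{equation}
where the limit is along any F\o lner net and the infimum is over non-empty finite
sets. We recall the reason for this well known identity. Order $\Lambda$ and let
$c_t$ be the change of entropy when $t$ is adjoined to its predecessors. Strong
subadditivity \cite{LR} gives $S_{B'}\geq\sum_{t\in B'}c_t$ for $B'\subseteq\Lambda$.
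Hence $|B|\,S_\Lambda\leq\sum_gS_{gB\cap\Lambda}=|\Lambda|\,S_B+o(|\Lambda|)$.

By (\ref{emean}) the function $s$ is upper semicontinuous, and it equals $\log n$
only at the trace. It is affine because the entropy of a mixture of two states
differs from the average of their entropies by at most $\log2$.

\begin{thm}\label{tgap}
Every invariant state of $\gA$ is a weak$^*$-limit of invariant pure states of the
form $\varphi=\varphi_0\circ\beta$. Here $\varphi_0$ is an invariant pure product
state, and $\beta$ is an automorphism which commutes with $\alpha$ and satisfies
$\beta^{\pm1}(\gA_\Lambda)\subseteq\gA_{\Lambda R}$ for some finite $R\subseteq G$
and all $\Lambda$. Each such $\varphi$ has mean entropy zero. It is the unique
ground state, with spectral gap one, of an invariant finite range interaction
consisting of commuting projections.
\end{thm}

\begin{thm}\label{tent}
Assume $G$ is countable and let $0\leq c<\log n$. Then the invariant pure states of
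mean entropy $c$ form a dense $G_\delta$-subset of the compact convex set
\[
E_c=\{\,\omega:\omega\text{ is an invariant state and }s(\omega)\geq c\,\}.
\]
\end{thm}

\begin{rem}
Theorem~\ref{tent} is optimal. No state outside $E_c$ is a limit of invariant states
of mean entropy $c$, and no pure state has mean entropy $\log n$. The theorem
implies that every invariant state $\omega$ is a limit of invariant pure states
$\varphi_k$ with $s(\varphi_k)\to s(\omega)$.
\end{rem}

\begin{cor}\label{cchain}
For each $0<c<\log n$ there is a translation invariant pure state $\varphi$ on
$\otimes_\Zi M_n$ with $s(\varphi)=c$. For this state
\[
\pi_\varphi(\gA_{(-\infty,0]})''\neq\pi_\varphi(\gA_{[1,\infty)})',
\]
and the Connes--Narnhofer--Thirring entropy of the shift is zero, and so differs
from the mean entropy.
\end{cor}

\begin{proof}
The state exists by Theorem~\ref{tent}. Theorem~2.2 of \cite{LvL} states that, for a
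translation invariant pure state, the two algebras coincide if and only if the mean
entropy is zero. The dynamical entropy of \cite{CNT} is defined through
decompositions of the state. It vanishes for a pure state since these are all
trivial.
\end{proof}

\begin{rem}
Half-chain Haag duality for all invariant pure states was asserted in \cite{KMSW}
and \cite{Moh}, and Corollary~\ref{cchain} contradicts this assertion. The
difficulties with those proofs are discussed in \cite{LvL}.
\end{rem}

Both theorems rest on three lemmas. Let $X=\{0,1,\ldots,n-1\}^G$, with the action
$(h\sigma)(t)=\sigma(h^{-1}t)$, and identify $C(X)$ with the diagonal subalgebra of
$\gA$. Let $\mu_p$ be the product measure on $X$ for which each coordinate is $1$
with probability $p$ and $0$ with probability $1-p$. The first lemma associates with
a configuration a family of tiles whose contents can be changed without changing the
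tiles.

\begin{lemma}\label{ltile}
Let $K\subseteq G$ be a finite set containing $e$, and let $N\geq1$ and $\eps>0$.
There are $p\in(0,1)$, a finite set $F\subseteq G$ and sets
$D_g(\sigma)\subseteq gF$, for $g\in G$ and $\sigma\in X$, such that
\begin{itemize}
\item[\rm(i)] $D_{hg}(h\sigma)=hD_g(\sigma)$, and $D_e(\sigma)$ depends on a fixed
finite set of coordinates of $\sigma$;
\item[\rm(ii)] for each $\sigma$ the sets $D_g(\sigma)$ are mutually disjoint, and
each is empty or has at least $N$ points;
\item[\rm(iii)] if $\sigma'=\sigma$ outside $\bigcup_gD_g(\sigma)$ then
$D_g(\sigma')=D_g(\sigma)$ for all $g$;
\item[\rm(iv)] $\mu_p\{\sigma:K\subseteq D_g(\sigma)\text{ for some }g\}>1-\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
The size condition in (ii) can be ignored. It is obtained afterwards by enlarging
$K$ to have at least $N$ points and replacing all smaller tiles by the empty set.
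Choose successively $C>0$, an integer $L\geq1$, $\eta\in(0,1)$ and an integer
$w\geq2$ such that
\begin{equation}\label{epar}
\frac1C<\frac\eps4,\qquad\frac{C^2}L<\frac\eps4,\qquad
\kappa:=|K|\,\big(\eta+(w+L)(1-\eta)^w\big)<\frac\eps{4C}.
\end{equation}

Let $W_0\subseteq G$ have $w$ points. Choose $a_1,\ldots,a_L$ inductively with
$a_j\notin B_jB_j^{-1}B_j$, where $B_j=W_0\cup\{a_1,\ldots,a_{j-1}\}$. Put
$W_j=W_0\cup\{a_j\}$ and $W=\bigcup_jW_j$. The sets $gW_j$, with $g\in G$ and
$1\leq j\leq L$, are all distinct. For suppose $gW_i=W_j$ with $i\leq j$, and write
$a_j=gu$ with $u\in W_i$. If $u=a_j$ then $g=e$ and $i=j$. Otherwise $u\in B_j$, and
any $u'\in W_0\setminus\{u\}$ satisfies $gu'\in W_0$. Then $g\in W_0W_0^{-1}$, so
$a_j\in B_jB_j^{-1}B_j$, a contradiction.

Let $F$ be far out in a F\o lner net and define $p$ by $L|F|p^{w+1}=C$. Thus $p\to0$
along the net. Given $Z\subseteq G$, call $t\in G$ \emph{good} if
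$tK\cap Z=\emptyset$ and $hW_0\cap Z\neq\emptyset$ for every $h\in tKW^{-1}$. If $Z$
contains each point independently with probability $\eta$, then a given $t$ fails to
be good with probability at most $\kappa$. So we can fix $Z$ such that all but at
most $\kappa|F|$ points of $F$ are good.

A \emph{marker} of $\sigma$ is a pair $(g,j)$, $1\leq j\leq L$, such that $\sigma=1$
on $gW_j$. It has label $j$ and it \emph{covers} the points of $gF$. Let
$T_g(\sigma)$ be the set of points $t$ covered by some marker $(g,j)$ such that all
other markers covering $t$ have label greater than $j$. These sets are mutually
disjoint. Put $Z_g(\sigma)=T_g(\sigma)\cap gZ$. Let $D_g(\sigma)$ consist of those
$t\in T_g(\sigma)\setminus gZ$ such that, for every $h\in tW^{-1}$, the set $hW_0$
contains a point of $Z_g(\sigma)$ at which $\sigma$ vanishes. Property (i) and
disjointness are immediate.

Let $\sigma'$ be as in (iii). The sets $Z_g(\sigma)$ meet no tile, so
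$\sigma'=\sigma$ on them. If $hW_j$ meets a tile $D_g(\sigma)$ then $hW_0$ contains
a point of $Z_g(\sigma)$ where $\sigma$ and $\sigma'$ both vanish, and $(h,j)$ is a
marker of neither. If $hW_j$ meets no tile then $\sigma'=\sigma$ on $hW_j$. Hence
the two configurations have the same markers, and so the same sets $T_g$ and $Z_g$.
As they agree on the $Z_g$ they have the same tiles. This proves (iii).

To prove (iv) put $K'=KW^{-1}W_0\supseteq K$ and consider the conditions
\begin{itemize}
\item[(a)] some marker covers $e$;
\item[(b)] the markers covering $e$ have distinct labels;
\item[(c)] each marker covering a point of $K'$ covers all of $K'$;
\item[(d)] $g^{-1}$ is good for each marker $(g,j)$ covering $e$;
\item[(e)] $\sigma$ vanishes on $K'$.
\end{itemize}
Conditions (a)--(c) give $K'\subseteq T_g(\sigma)$, where $(g,j)$ is the marker of
least label covering $e$. By (d) the set $K$ misses $gZ$, while for $h\in KW^{-1}$
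the set $hW_0\subseteq K'$ meets $gZ$. Together with (e) this gives
$K\subseteq D_g(\sigma)$.

It remains to estimate probabilities. A given pair is a marker with probability
$p^{w+1}$, so the expected number of markers covering $e$ is $C$. For two pairs with
disjoint sets $gW_j$ these events are independent. Each $gW_j$ meets at most
$L(w+1)^2$ of the other sets, and two distinct pairs are both markers with
probability at most $p^{w+2}$. So the expected number of ordered pairs of distinct
overlapping markers, both covering $e$, is at most $\theta=CL(w+1)^2p$. In
particular the number of markers covering $e$ has variance at most $C+\theta$. Using
Chebyshev's inequality for (a), and union bounds for the rest, we find that (a)--(e)
fail with probabilities at most
\[
\frac{C+\theta}{C^2},\qquad\frac{C^2}L+\theta,\qquad
\frac C{|F|}\sum_{k\in K'}|F\triangle Fk^{-1}|,\qquad C\kappa,\qquad|K'|\,p,
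\]
respectively. By (\ref{epar}) the sum is less than $\eps$ when $F$ is far enough out
in the net.
\end{proof}

We translate the lemma into operators. Below $D$ and $D'$ run over the subsets of
$F$ with at least $N$ points. Let $q_{g,D}\in C(X)$ be the characteristic function
of $\{\sigma:D_g(\sigma)=gD\}$. By (i) it is a local projection and
$q_{g,D}=\alpha_g(q_{e,D})$. Properties (ii) and (iii) give
\begin{align}
&q_{g,D}\,q_{g',D'}=0\quad\text{if }(g,D)\neq(g',D')\text{ and }
gD\cap g'D'\neq\emptyset,\label{eorth}\\
&q_{g,D}\quad\text{and}\quad q_{g,D}\,q_{g',D'}\quad\text{belong to }
\gA_{G\setminus gD}.\label{ecomm}
\end{align}
Put $m_D=\int q_{e,D}\,d\mu_p$. Since $K\subseteq gD$ if and only if $g^{-1}\in D^K$,
the probabilities that $\{e\}$ and $K$ lie in a tile are, respectively,
\begin{equation}\label{emass}
\sum_Dm_D|D|\leq1\qquad\text{and}\qquad\sum_Dm_D|D^K|>1-\eps.
\end{equation}

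The second lemma supplies states with which to fill the tiles. They are approximate
error correcting codes with prescribed local expectations. We write $\|\cdot\|_1$
and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms.

\begin{lemma}\label{lcode}
Let $\omega$ be an invariant state, $0\leq b<s(\omega)$ and $0<\eps<1/2$. Let
$K\ni e$ be finite and let $\gF\subseteq\gA_K$ be a finite set of contractions
annihilated by $\omega$. There is an $N$ with the following property. For each finite
$D\subseteq G$ with $|D|\geq N$ there is an operator
$V_D\colon\Ci^M\to\otimes_D\Ci^n$, where $M=\lfloor\exp(b|D|)\rfloor$, such that
$V_DV_D^*$ is a density matrix of entropy at least $b|D|-\log4$ and
\[
\sum_{t\in D^K}\|V_D^*\,\alpha_t(y)\,V_D\|_1\leq4\eps|D|\qquad(y\in\gF).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{ltile} to $K$ and $\eps$, and let $\ell$ be the size of the
resulting set $F$. It does not depend on $D$. By (iv) and invariance there is a
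$\sigma$ such that $tK$ lies in a tile for all but at most $\eps|D|$ points
$t\in D^K$. Partition $D$ into its non-empty intersections with these tiles and
single points. Let $\rho$ be the tensor product of the restrictions of $\omega$ to
the pieces. We identify states of $\gA_D$ with their density matrices. Then
\begin{equation}\label{erho}
\sum_{t\in D^K}|\rho(\alpha_t(y))|\leq\eps|D|\qquad(y\in\gF).
\end{equation}

In the state $\rho$ the observable $-\log\rho$ is a sum of at most $|D|$ independent
variables. Each has second moment at most $n^\ell$, because $r\log^2r\leq1$ on
$[0,1]$. By (\ref{emean}) the mean of the sum is at least $s(\omega)|D|$. Fix $b'$
with $b<b'<s(\omega)$. By Chebyshev's inequality the eigenvalues of $\rho$ exceeding
$\exp(-b'|D|)$ have sum at most $\eps$ once $|D|$ is large. Deleting them and
normalizing we obtain a density matrix $\rho'$ with
\begin{equation}\label{eflat}
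\|\rho'-\rho\|_1\leq2\eps,\qquad\|\rho'\|\leq2\exp(-b'|D|).
\end{equation}

Let $(\xi_a)$ be an orthonormal basis of eigenvectors of $\rho'$, with eigenvalues
$r_a$. Let $z_{ai}$ be independent and uniformly distributed on the unit circle, and
let $V$ map the $i$-th basis vector of $\Ci^M$ to
$M^{-1/2}\sum_ar_a^{1/2}z_{ai}\,\xi_a$. Then $\Tr V^*V=1$ and, for a contraction
$x\in\gA_D$,
\[
(V^*xV)_{ij}=M^{-1}\sum_{a,a'}(r_ar_{a'})^{1/2}\langle\xi_a,x\xi_{a'}\rangle\,
\overline{z_{ai}}\,z_{a'j}.
\]
The terms with $(a,i)=(a',j)$ contribute $\delta_{ij}\rho'(x)/M$. For fixed $i,j$
the remaining monomials $\overline{z_{ai}}z_{a'j}$ are orthonormal. Therefore
\[
\mathbf E\,\big\|V^*xV-M^{-1}\rho'(x)1\big\|_2^2
\leq\sum_{a,a'}r_ar_{a'}|\langle\xi_a,x\xi_{a'}\rangle|^2\leq\|\rho'\|.
\]
Sum this over $x=1$ and $x=\alpha_t(y)$, with $t\in D^K$ and $y\in\gF$. The total is
at most $2(1+|\gF||D|)\exp(-b'|D|)$, which is at most $\eps^2/M$ for large $|D|$.
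Hence there is a choice $V_D$ of $V$ such that
\[
\big\|V_D^*xV_D-M^{-1}\rho'(x)1\big\|_2\leq\eps M^{-1/2}
\]
for all these $x$. It follows that $\|V_D^*xV_D\|_1\leq|\rho'(x)|+\eps$, and the
required estimate follows from (\ref{erho}) and (\ref{eflat}). The case $x=1$ gives
$\Tr(V_D^*V_D)^2\leq2/M$. So the entropy of $V_DV_D^*$ is at least
$-\log\Tr(V_D^*V_D)^2\geq\log(M/2)\geq b|D|-\log4$.
\end{proof}

Now fix data as in Lemma~\ref{lcode}, and apply Lemma~\ref{ltile} with the same $K$
and $\eps$ and the resulting $N$. Let $\rho_D$ be the state of $\gA_D$ with density
$V_DV_D^*$.

\begin{lemma}\label{lglue}
Let $\nu$ be a state of $\gA$ such that
\begin{equation}\label{eglue}
\nu(q_{g,D}\,\alpha_g(z))=m_D\,\rho_D(z)
\end{equation}
for all $g$, $D$ and $z\in\gA_D$. Then $|\nu(y)|\leq5\eps$ and $d_y(\nu)\leq10\eps$
for all $y\in\gF$.
\end{lemma}

\begin{proof}
It suffices to show that $|\psi(y)|\leq5\eps$ whenever $0\leq\psi\leq\nu$. Let $q$
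be the sum of those $q_{g,D}$ for which $K\subseteq gD$. By
(\ref{eorth})--(\ref{emass}) it is a projection which commutes with $y$, and
$\nu(q)>1-\eps$. Hence $|\psi((1-q)y)|\leq\eps$.

By (\ref{ecomm}) the functional $z\mapsto\psi(q_{g,D}\alpha_g(z))$ on $\gA_D$ is
positive and dominated by $m_D\rho_D$. Its density is therefore $m_DV_DTV_D^*$ for
some $0\leq T\leq1$. Taking $z=\alpha_t(y)$ with $t=g^{-1}\in D^K$, and summing, we
obtain
\[
|\psi(qy)|\leq\sum_Dm_D\sum_{t\in D^K}\|V_D^*\alpha_t(y)V_D\|_1
\leq4\eps\sum_Dm_D|D|\leq4\eps.\qedhere
\]
\end{proof}

Every neighbourhood of $\omega$ contains a set
$\{\nu:|\nu(y)|\leq5\eps\text{ for }y\in\gF\}$ with $\gF$ and $\eps$ as above. It
remains to realize (\ref{eglue}) in two different ways.

\begin{proof}[Proof of Theorem~\ref{tgap}]
By mixing the given state $\omega$ with a small multiple of the trace we may assume
$s(\omega)>0$. Take $b=0$. Then $M=1$ and each $\rho_D$ is a vector state. Let
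$\xi=((1-p)^{1/2},p^{1/2},0,\ldots,0)\in\Ci^n$ and let $\varphi_0$ be the
corresponding pure product state. Its restriction to $C(X)$ is $\mu_p$. Choose
unitaries $v_D\in\gA_D$ such that $v_D\,\xi^{\otimes D}$ represents $\rho_D$. By
(\ref{ecomm}) the elements
\[
u_{g,D}=q_{g,D}\,\alpha_g(v_D)+1-q_{g,D}
\]
are unitary. They satisfy $u_{g,D}=\alpha_g(u_{e,D})\in\gA_{gQ}$ for a fixed finite
set $Q\ni e$.

Let $q=q_{g,D}$ and $q'=q_{g',D'}$ belong to distinct pairs, and let $z\in\gA_{gD}$
and $z'\in\gA_{g'D'}$. Then (\ref{ecomm}) gives
\[
(qz)(q'z')=qq'zz',\qquad(q'z')(qz)=qq'z'z.
\]
By (\ref{eorth}) either $qq'=0$ or $zz'=z'z$. Hence $qz$ commutes with $q'z'$. In
particular the unitaries $u_{g,D}$ commute with each other, and $u_{g',D'}$ commutes
with $qz$.

For local $x$ put $\beta(x)=u^*xu$, where $u$ is the product of the $u_{g,D}$ over
any sufficiently large finite set of pairs. By commutativity this is well defined.
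It extends to an automorphism, whose inverse is given by $x\mapsto uxu^*$. It
commutes with $\alpha$, and $\beta^{\pm1}(\gA_\Lambda)\subseteq\gA_{\Lambda R}$ with
$R=Q^{-1}Q$. Moreover
\[
\beta(q_{g,D}\,\alpha_g(z))=q_{g,D}\,\alpha_g(v_D^*zv_D)\qquad(z\in\gA_D).
\]
Since $\varphi_0$ is a product state and $q_{g,D}\in\gA_{G\setminus gD}$, the
invariant pure state $\varphi=\varphi_0\circ\beta$ satisfies (\ref{eglue}). Density
now follows from Lemma~\ref{lglue}.

Let $P_g$ be the projection onto $\xi$ at the site $g$. The automorphism $\beta$
conjugates the dynamics of the interaction $\{\beta^{-1}(1-P_g)\}_{g\in G}$ to that
of the on-site interaction $\{1-P_g\}_{g\in G}$. The latter has $\varphi_0$ as its
unique ground state, with gap one. This proves the ground state assertion. Finally,
$\beta^{-1}(\prod_{g\in\Lambda^R}P_g)$ is a projection in $\gA_\Lambda$ of
normalized trace $n^{-|\Lambda^R|}$ at which $\varphi$ takes the value one. Hence
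$S_\Lambda(\varphi)\leq(|\Lambda|-|\Lambda^R|)\log n$ and $s(\varphi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tent}]
The set $E_c$ is compact and metrizable. For $k\geq1$, and $x$ in a countable set of
local elements with dense span, the sets
\[
O(k)=\{\nu\in E_c:s(\nu)<c+1/k\},\qquad O(x,k)=\{\nu\in E_c:d_x(\nu)<1/k\}
\]
are open in $E_c$. By Lemma~\ref{ld} their intersection consists exactly of the
invariant pure states of mean entropy $c$. By Baire's theorem it suffices to show
that each is dense. Mixing with the trace shows that it is enough to approximate
states $\omega$ with $s(\omega)>c$.

By Theorem~\ref{tgap} each convex neighbourhood of $\omega$ contains an invariant
state of mean entropy zero. Since $s$ is affine it also contains one of mean entropy
$c$. So $O(k)$ is dense.

To treat $O(x,k)$, choose $b$ with $c<b<s(\omega)$. Choose $K$ and $\gF$ so that $\gF$
contains a non-zero scalar multiple of $x-\omega(x)1$, as well as the elements needed
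to specify a given neighbourhood of $\omega$. Take $\eps$ small, and increase the
number $N$ of Lemma~\ref{lcode} if necessary, so that
\begin{equation}\label{eb}
b(1-\eps)-N^{-1}\log4\geq c.
\end{equation}
For $\sigma\in X$ let $\nu_\sigma$ be the tensor product of the states
$\rho_D\circ\alpha_{g^{-1}}$ on the tiles $gD=D_g(\sigma)$ and, at each remaining
site $t$, the vector state of the basis vector with index $\sigma(t)$. The
restriction of $\nu_\sigma$ to a local algebra depends on finitely many coordinates
of $\sigma$, and $\nu_{h\sigma}=\nu_\sigma\circ\alpha_{h^{-1}}$. Hence
\[
\nu=\int\nu_\sigma\,d\mu_p(\sigma)
\]
is an invariant state.

The measure defined by $\nu_\sigma$ on $X$ is carried by the configurations which
agree with $\sigma$ outside the tiles. So Lemma~\ref{ltile}(iii) gives
$\nu_\sigma(q_{g,D})=q_{g,D}(\sigma)\in\{0,1\}$. By the Cauchy--Schwarz inequality
\[
\nu_\sigma(q_{g,D}\,\alpha_g(z))=q_{g,D}(\sigma)\,\rho_D(z)\qquad(z\in\gA_D),
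\]
and integration yields (\ref{eglue}). By Lemma~\ref{lglue}, if $\eps$ is small enough
then $\nu$ lies in the given neighbourhood and $d_x(\nu)<1/k$.

It remains to check that $\nu\in E_c$. Entropy is concave, non-negative and additive
on product states. Counting only the tiles $D_g(\sigma)$ with $gF\subseteq\Lambda$ we
find
\[
S_\Lambda(\nu)\geq\int S_\Lambda(\nu_\sigma)\,d\mu_p(\sigma)
\geq|\Lambda^F|\sum_Dm_D\,(b|D|-\log4).
\]
Now (\ref{emass}) gives $\sum_Dm_D|D|>1-\eps$ and $\sum_Dm_D\leq1/N$. Hence
$s(\nu)\geq c$ by (\ref{eb}).
\end{proof}

\section{General shifts}

Let $A$ be a unital $C^*$-algebra and $\gA=\otimes_GA$ the minimal tensor product,
with the shift $\alpha$. For $a\in A$ let $a_g$ denote its copy at the site $g$.
Neither separability nor nuclearity is assumed.

\begin{thm}\label{tshift}
Let $G$ be an infinite discrete group and $A\neq\Ci$. The following conditions are
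equivalent:
\begin{itemize}
\item[\rm(1)] the invariant pure states of $\gA$ are weak$^*$-dense in the invariant
states;
\item[\rm(2)] $G$ is amenable and $A$ is prime.
\end{itemize}
\end{thm}

We use one lemma for each implication. The first adapts the purity argument in
Proposition~4.2 of \cite{BKR}.

\begin{lemma}\label{lcomp}
Let $\pi$ be an irreducible representation of $A$ on $\ch$, let
$\ch_0\subseteq\ch$ be a non-zero finite-dimensional subspace, and let
$\gamma\colon A\to B(\ch_0)$ be the compression of $\pi$. Let
$\Gamma=\otimes_G\gamma$ be the corresponding unital completely positive map from
$\gA$ to $\otimes_GB(\ch_0)$. If $\varphi$ is a pure state of $\otimes_GB(\ch_0)$
then $\varphi\circ\Gamma$ is pure.
\end{lemma}

\begin{proof}
Let $0\leq\psi\leq\varphi\circ\Gamma$ and let $\Lambda$ be finite. The restriction
of $\varphi\circ\Gamma$ to $\gA_\Lambda$ is normal in the irreducible representation
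$\otimes_\Lambda\pi$, with a density supported by $\otimes_\Lambda\ch_0$. So the
restriction of $\psi$ is normal too. By Kaplansky's density theorem its density is
dominated by the first one. Thus $\psi=\psi_\Lambda\circ\Gamma$ on $\gA_\Lambda$,
where $0\leq\psi_\Lambda\leq\varphi$ on $\otimes_\Lambda B(\ch_0)$. Irreducibility
implies that $\gamma$ is surjective, so the $\psi_\Lambda$ are consistent. They
define a positive functional dominated by $\varphi$, which must be $\psi(1)\varphi$.
Hence $\psi=\psi(1)\,\varphi\circ\Gamma$.
\end{proof}

The second lemma is analogous to the Kesten--Stigum reconstruction bound for
classical spins on a tree (see \cite{Lyo}). Let $\lambda$ be the left regular
representation of $G$.

\begin{lemma}\label{lspec}
Let $\kappa$ be a finitely supported symmetric probability measure on $G$ and put
$r=\|\lambda(\kappa)\|$. If $\varphi$ is an invariant pure state of $\gA$, and
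$a\in A$ is a selfadjoint contraction, then
\[
\sum_g\kappa(g)\,\big(\varphi(a_ea_g)-\varphi(a_e)^2\big)\leq r.
\]
\end{lemma}

\begin{proof}
Let $\pi$, $U$ and $\Omega$ be the covariant representation and invariant cyclic
vector of $\varphi$. Put $b_g=a_g-\varphi(a_e)1$, $\eta=\pi(b_e)\Omega$ and
$T=\sum_g\kappa(g)U_g$. Then $\|\eta\|\leq1$ and the left hand side equals
$\langle\eta,T\eta\rangle$. So it suffices to prove that $\zeta=f(T)\eta$ is zero
for each real continuous function $f$ on $[-1,1]$ which vanishes on $[-r,r]$.

Choose real polynomials $f_k$ converging uniformly to $f$, and write
$f_k(\kappa)=\sum_gc_k(g)\,g$ in the group ring. Then
$\|c_k\|_{\ell^2}\leq\|f_k(\lambda(\kappa))\|\to0$. The selfadjoint elements
$y_k=\sum_gc_k(g)b_g$ therefore satisfy $\|[y_k,z]\|\to0$ for every local $z$. Also
$\pi(y_k)\Omega=f_k(T)\eta\to\zeta$, and $\zeta\perp\Omega$ since $\varphi(y_k)=0$.
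Passing to the limit in $\varphi([y_k,z])$ gives
\[
\langle\zeta,Y\Omega\rangle=\langle\Omega,Y\zeta\rangle
\]
for $Y=\pi(z)$. By irreducibility this holds for all bounded operators $Y$. Choosing
$Y$ with $Y\Omega=\zeta$ and $Y\zeta=0$ we conclude that $\zeta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tshift}]
(1)$\Rightarrow$(2). The necessity of primeness is seen as in Remark~4.3 of
\cite{BKR}. If $A$ is not prime there are non-zero positive $x,y\in A$ with
$xAy=0$. Then $x_e\gA y_e=0$, so $\varphi(x_e)\varphi(y_e)=0$ for every pure state
$\varphi$. This closed condition fails for a suitable invariant product state.

If $G$ is not amenable then Kesten's theorem \cite{Kes}, applied to a non-amenable
finitely generated subgroup, provides a $\kappa$ as in Lemma~\ref{lspec} with $r<1$.
Since $A\neq\Ci$ there are a selfadjoint contraction $a\in A$ and states
$\omega_\pm$ of $A$ with $\omega_\pm(a)=\pm1$. The invariant state
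$\omega=\frac12(\otimes_G\omega_++\otimes_G\omega_-)$ satisfies $\omega(a_e)=0$ and
$\omega(a_ea_g)=1$ for all $g$. By Lemma~\ref{lspec} it is not a limit of invariant
pure states.

(2)$\Rightarrow$(1). Let $\omega$ be an invariant state, $K\ni e$ a finite set,
$\gF\subseteq\gA_K$ a finite set of contractions and $\eps>0$. Choose a separable
unital $C^*$-subalgebra $B\neq\Ci$ of $A$ with $\gF\subseteq\otimes_KB$, and a dense
sequence $(b_k)$ in its unit sphere. The sets $\{\pi:\|\pi(b_k)\|>1/2\}$ are
non-empty and open in the spectrum of $A$, and they are dense because $A$ is prime.
The spectrum is a Baire space (\cite{Dix}, 3.3.2 and 3.4.13). Hence $A$ has an
irreducible representation $\pi$, on a space $\ch$, which is faithful on $B$.

Apply Lemma~\ref{ltile} to $K$ and $\eps$, with $n=2$ and $N=1$. For each non-empty
$D\subseteq F$ the representation $\otimes_D\pi$ is faithful on $\otimes_DB$. So the
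restriction of $\omega$ to this algebra is a limit of convex combinations of vector
states (\cite{Dix}, 3.4.1), and the vectors may be taken in the algebraic tensor
product. Only finitely many sets $D$ occur. Hence there are a subspace
$\ch_0\subseteq\ch$ with $2\leq\dim\ch_0<\infty$ and states $\rho_D$ of
$\otimes_DB(\ch_0)$ such that, with $\Gamma$ as in Lemma~\ref{lcomp},
\[
|\rho_D(\Gamma(\alpha_t(x)))-\omega(x)|<\eps\qquad(t\in D^K,\ x\in\gF).
\]

Let $\nu_\sigma$ be the state of $\otimes_GB(\ch_0)$ which is the product of the
translates of the $\rho_D$ on the tiles $gD=D_g(\sigma)$ and the trace at the
remaining sites. Then $\nu=\int\nu_\sigma\,d\mu_p(\sigma)$ is invariant. If $K$ lies
in a tile of $\sigma$ then $|\nu_\sigma(\Gamma(x))-\omega(x)|<\eps$ for $x\in\gF$.
So Lemma~\ref{ltile}(iv) gives $|\nu(\Gamma(x))-\omega(x)|<3\eps$. By
Theorem~\ref{tgap} there is an invariant pure state $\varphi$ of $\otimes_GB(\ch_0)$
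which satisfies the same inequalities. The state $\varphi\circ\Gamma$ is invariant
because $\Gamma$ intertwines the shifts, and it is pure by Lemma~\ref{lcomp}.
\end{proof}

\begin{thebibliography}{KMSW}

\bibitem[BKR]{BKR} O. Bratteli, A. Kishimoto and D. W. Robinson, Abundance of
invariant and almost invariant pure states of $C^*$-dynamical systems,
arXiv:funct-an/9607003.

\bibitem[CNT]{CNT} A. Connes, H. Narnhofer and W. Thirring, Dynamical entropy of
$C^*$ algebras and von Neumann algebras, \emph{Commun. Math. Phys.} 112 (1987),
691--719.

\bibitem[Dix]{Dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[FHM]{FHM} M. Fannes, B. Haegeman and M. Mosonyi, Entropy growth of
shift-invariant states on a quantum spin chain, \emph{J. Math. Phys.} 44 (2003),
6005--6019.

\bibitem[FNW]{FNW} M. Fannes, B. Nachtergaele and R. F. Werner, Abundance of
translation invariant pure states on quantum spin chains, \emph{Lett. Math. Phys.}
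25 (1992), 249--258.

\bibitem[FZ]{FZ} S. Farkas and Z. Zimbor\'as, On the sharpness of the
zero-entropy-density conjecture, \emph{J. Math. Phys.} 46 (2005), 123301.

\bibitem[HHWY]{HHWY} P. Hayden, M. Horodecki, A. Winter and J. Yard, A decoupling
approach to the quantum capacity, \emph{Open Syst. Inf. Dyn.} 15 (2008), 7--19.

\bibitem[Hed]{Hed} G. A. Hedlund, Endomorphisms and automorphisms of the shift
dynamical system, \emph{Math. Systems Theory} 3 (1969), 320--375.

\bibitem[Kes]{Kes} H. Kesten, Full Banach mean values on countable groups,
\emph{Math. Scand.} 7 (1959), 146--156.

\bibitem[KMSW]{KMSW} M. Keyl, T. Matsui, D. Schlingemann and R. F. Werner, On Haag
duality for pure states of quantum spin chains, \emph{Rev. Math. Phys.} 20 (2008),
707--724.

\bibitem[Kis]{Kis} A. Kishimoto, Freely acting automorphisms of $C^*$-algebras,
\emph{Yokohama Math. J.} 30 (1982), 39--47.

\bibitem[LR]{LR} E. H. Lieb and M. B. Ruskai, Proof of the strong subadditivity of
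quantum-mechanical entropy, \emph{J. Math. Phys.} 14 (1973), 1938--1941.

\bibitem[LvL]{LvL} R. Liu and L. van Luijk, An entropic characterization of Haag
duality, arXiv:2609.13550.

\bibitem[LY]{LY} R. Liu and J. Yi, Translation-invariant pure states with exotic
half-chain factors, arXiv:2610.24154.

\bibitem[Lyo]{Lyo} R. Lyons, Factors of IID on trees, \emph{Combin. Probab.
Comput.} 26 (2017), 285--300.

\bibitem[Moh]{Moh} A. Mohari, Translation invariant pure state on
$\otimes_\Zi M_d(\Ci)$ and Haag duality, \emph{Complex Anal. Oper. Theory} 8 (2014),
745--789.

\bibitem[OlP]{OlP} D. Olesen and G. K. Pedersen, Applications of the Connes spectrum
to $C^*$-dynamical systems, III, \emph{J. Funct. Anal.} 45 (1982), 357--390.

\bibitem[OW1]{OW1} D. S. Ornstein and B. Weiss, Every transformation is bilaterally
deterministic, \emph{Israel J. Math.} 21 (1975), 154--158.

\bibitem[OW2]{OW2} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for
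actions of amenable groups, \emph{J. Analyse Math.} 48 (1987), 1--141.

\end{thebibliography}

\end{document}
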